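# Online Resource Allocation with Supply Costs and Deadlines: The Exact Competitive Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a provider who pays a convex supply cost $f$ per unit of time and serves customers that arrive online, each with a demand and a deadline. For power costs this is the online speed scaling problem of Yao, Demers and Shenker, whose optimal competitive ratio has, to our knowledge, been open since 1995 for every exponent. We determine the optimal ratio for every differentiable, strictly convex, superlinear $f$. An $\alpha$-competitive algorithm exists if and only if a first-order differential inequality with an advanced argument has a solution. For $f(y)=ay^s$ the optimal ratio is

$$\min_{h>0}\ \frac{e^{(s-1)h}-1}{(s-1)h^s}.$$

This is about $1.544$ for quadratic costs and $2.814$ for cubic costs, where the previous guarantees were $2.4$ and $6.7$. A deterministic algorithm attains it, and no randomized algorithm does better. We also derive a posted-price mechanism for customers with private valuations.

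## 1. Introduction

The cost of running a computing or networking system is usually convex in its load. Tan, Leon-Garcia, Wu and Tsang [1] asked for the best online guarantee under such supply costs. They answered with differential equations whose solvability is necessary and sufficient for a given competitive ratio in social welfare. In their model with time slots, a customer's consumption in every slot is fixed when she arrives.

Much of the demand in these systems is flexible. A batch job in a data center or a charging electric vehicle only has to finish by a deadline. The provider must then decide not only whom to serve, but also when. This paper gives an exact answer to the second question.

The difficulty is the pace of service. A provider who works quickly pays high marginal costs, which are wasted if no one else arrives. A provider who works slowly keeps a backlog, which becomes expensive if demand rises. Unlike in [1], one utilization level per resource does not describe the state, because the backlog can have many deadlines and can be rescheduled at any time. We show that a scalar inequality nevertheless determines the optimal ratio.

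### 1.1 Related Work

Online allocation with production costs was introduced by Blum et al. [2]. Huang and Kim [3] found the optimal welfare ratio for power costs, Tan et al. [1] added capacity limits, and Sang, Sun and Tan [4] studied the family of optimal designs. These works fix each allocation on arrival. Deferring service cannot improve their welfare ratios, since their hard instances fit inside a single time window.

Minimizing the cost $\int y(t)^s\,dt$ of deferrable demand was introduced by Yao, Demers and Shenker [5], who gave a $2^{s-1}s^s$-competitive algorithm. Bansal, Kimbrel and Pruhs [6] obtained the ratios $s^s$ and $2(s/(s-1))^se^s$, and showed that $e$ is the optimal ratio for the peak rate. Bansal, Chan, Katz and Pruhs [7] obtained $2.4$ for $s=2$ and $6.7$ for $s=3$, and proved the lower bound $e^{s-1}/s$. These are the best previous bounds we know.

When customers can be rejected, one minimizes supply cost plus lost value. Chan, Lam and Li [8] obtained the ratio $s^s+2es$ for this objective, and Kling and Pietrzyk [9] improved it to $s^s$.

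We use several known ideas. Our description of the offline optimum is an instance of Fujishige's decomposition of polymatroids [10]. Our algorithm can be viewed as randomized doubling [11], averaged over its random offset. Our lower bound uses a random instance and a martingale. Minimax and martingale arguments were recently used for online upper bounds by Kesselheim et al. [12].

### 1.2 Major Contributions

We give an algorithm $\mathrm{VS}_\Psi$ that spreads demand over virtual servers, whose rates are set by a design function $\Psi$. Theorem 1 gives a condition on $\Psi$ under which $\mathrm{VS}_\Psi$ is $\alpha$-competitive. It also shows that the condition can be met whenever any $\alpha$-competitive algorithm exists. Theorem 2 solves the condition for power costs:

| Exponent | Previous lower bound | Previous upper bound | Optimal ratio |
|---|---|---|---|
| $s=2$ | $1.36$ | $2.4$ | $1.544\ldots$ |
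| $s=3$ | $2.46$ | $6.7$ | $2.814\ldots$ |
| $s\to\infty$ | $e^{s-1}/s$ | $(2+o(1))e^{s+1}$ | $(1+O(1/s))\,e^{s-1}/s$ |

Theorem 3 turns the algorithm into a posted-price mechanism that never runs a deficit. For supply cost plus lost value, it replaces $s^s$ by a ratio of at most $(1+e)^{s-1}$. We do not claim that this last ratio is optimal.

## 2. The Basic Resource Allocation Model

### 2.1 The Basic Model

Customers $n\in\mathcal N=\{1,\dots,N\}$ arrive at times $t_1\le\dots\le t_N$. On arrival, customer $n$ reveals a demand $r_n>0$ and a deadline $d_n>t_n$. She must receive exactly $r_n$ units of service during her *window* $[t_n,d_n]$. Service can be interrupted and shared among customers. If $y(t)$ is the total service rate at time $t$, the provider pays $\int f(y(t))\,dt$.

We write $[n]=\{1,\dots,n\}$. For a set $J$ of customers, $r(J)$ is their total demand and $\ell(J)$ is the length of the union of their windows.

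### 2.2 Assumptions

**Assumption 1.** The function $f:[0,\infty)\to[0,\infty)$ is continuously differentiable with $f(0)=0$, and $f'$ is strictly increasing and unbounded.

Demands need not be small, and no bound on demands or windows is known in advance.

### 2.3 Competitive Analysis

Let $C_{\mathsf{opt}}(J)$ be the minimum offline cost of serving the customers in $J$. An online algorithm is *$\alpha$-competitive* if its cost is at most $\alpha\,C_{\mathsf{opt}}(\mathcal N)$ on every instance. For a randomized algorithm we use the expected cost, with the instance fixed in advance. We denote the infimum of all achievable ratios by $\alpha_*(f)$.

## 3. The Algorithm and Structural Results

### 3.1 $\mathrm{VS}_\Psi$: How It Works

For a rate $\lambda\ge0$, define

$$L_\lambda(J)=\max_{S\subseteq J}\big(r(S)-\lambda\,\ell(S)\big),\qquad x_n(\lambda)=r_n-\big(L_\lambda([n])-L_\lambda([n-1])\big).$$

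Informally, $L_\lambda(J)$ is the demand that a system of capacity $\lambda$ must drop, and $x_n(\lambda)$ is the part of customer $n$ that still fits when she arrives. The function $x_n$ is known at time $t_n$. The following lemma is proved in Appendix A.1.

**Lemma 1.**

(a) Each $x_n$ is continuous and nondecreasing, with $x_n(0)=0$. If the customers in $[n]$ can be served at rate at most $\lambda$, then $x_n(\lambda)=r_n$.

(b) Give a server of rate $\lambda$ at most $x_n(\lambda)$ units of each customer $n$. If it runs earliest deadline first (EDF), it meets all deadlines.

(c) The set function $C_{\mathsf{opt}}$ is supermodular, and

$$C_{\mathsf{opt}}(\mathcal N)=\sum_{n}\int_0^\infty f'(\lambda)\,dx_n(\lambda).\tag{1}$$

**Definition 1.** A *design function* is a nondecreasing, convex, continuously differentiable function $\Psi:\mathbb R\to[0,\infty)$ whose derivative $\psi=\Psi'$ is unbounded.

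Since $\Psi\ge0$, we have $\int_{-\infty}^z\psi\le\Psi(z)$, and $\psi(z)\to0$ as $z\to-\infty$.

> **Algorithm 1: Virtual servers with design function $\Psi$ ($\mathrm{VS}_\Psi$)**
>
> 1. For each $z\in\mathbb R$, keep a virtual server that runs EDF at rate $\psi(z)$ whenever it has work.
> 2. When customer $n$ arrives, give server $z$ the amount $x_n(\psi(z))-x_n(\psi(z-1))$, due at $d_n$.
> 3. At each time, serve each customer at the integral over $z$ of the rates at which the virtual servers serve her.

By Lemma 1(a), the amounts in step 2 are nonnegative, and their integral over $z$ telescopes to $r_n$. By Lemma 1(b), every virtual server meets its deadlines. Hence $\mathrm{VS}_\Psi$ is feasible for every design function.

### 3.2 Conditions for $\mathrm{VS}_\Psi$ to Be $\alpha$-Competitive

**Theorem 1.** Let $f$ satisfy Assumption 1 and let $\alpha\ge1$. Consider the inequality

$$\mathsf D(\alpha):\qquad \int_z^{z+1}f'\big(\Psi(u)\big)\,du\ \le\ \alpha\, f'\big(\Psi'(z)\big)\qquad\text{for all }z\in\mathbb R.$$

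- **Sufficiency.** If a design function $\Psi$ satisfies $\mathsf D(\alpha)$, then $\mathrm{VS}_\Psi$ is $\alpha$-competitive.
- **Necessity.** Suppose that for every $\epsilon>0$, some randomized online algorithm is $(\alpha+\epsilon)$-competitive on instances with a common deadline. Then some design function satisfies $\mathsf D(\alpha)$.

The proof is given in Appendix A.

(**Intuition of Theorem 1**) Consider a unit of demand that first fits at capacity $\psi(z)$. By (1), it adds $f'(\psi(z))$ to the offline cost. The algorithm spreads it over the servers in $[z,z+1]$. The servers below $u$ have total rate at most $\Psi(u)$, so work on server $u$ can be charged the marginal cost $f'(\Psi(u))$. Inequality $\mathsf D(\alpha)$ compares these two charges.

For necessity, we release customers at random times, chosen so that the marginal cost of a virtual-server schedule is a martingale. No online algorithm can then gain in expectation by running ahead of that schedule or behind it.

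### 3.3 Structural Analysis for Optimal Design

Applying both parts of Theorem 1 at the infimum of the achievable ratios gives the following.

**Proposition 1.** The ratio $\alpha_*(f)$ is the least $\alpha\ge1$ for which a design function satisfies $\mathsf D(\alpha)$, and is infinite if there is none. When finite, it is attained by a deterministic algorithm. It does not decrease if all customers have the same deadline.

## 4. Case Study: $f(y)=ay^s$

### 4.1 Optimal Competitive Ratios

For $a>0$ and $s>1$, define

$$R_s(h)=\frac{e^{(s-1)h}-1}{(s-1)h^s},\qquad h>0.$$

**Theorem 2.** For $f(y)=ay^s$, the algorithm $\mathrm{VS}_\Psi$ with $\Psi(z)=e^{hz}$ is $R_s(h)$-competitive. The optimal ratio is

$$\alpha_*(f)=\min_{h>0}R_s(h)=\frac1s\left(\frac{e^{h_s}}{h_s}\right)^{s-1},$$

where $h_s$ is the unique positive root of $(s-1)h=s\big(1-e^{-(s-1)h}\big)$.

*Proof.* Here $\mathsf D(\alpha)$ reads

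$$\int_z^{z+1}\Psi(u)^{s-1}\,du\le\alpha\,\Psi'(z)^{s-1}.\tag{2}$$

The function $e^{hz}$ satisfies (2) with equality when $\alpha=R_s(h)$. This proves the first claim.

Conversely, let a design function satisfy (2). If $\Psi(z)=0$, then $\Psi'(z)=0$, so (2) forces $\Psi(z+1)=0$. Repeating this gives $\Psi\equiv0$, which is excluded. Hence $\Psi>0$.

Put $h=\inf_z\Psi'(z)/\Psi(z)$. Monotonicity and (2) give $h\ge\alpha^{-1/(s-1)}>0$. Since $\Psi(u)\ge\Psi(z)e^{h(u-z)}$ for $u\ge z$, (2) yields

$$\alpha\left(\frac{\Psi'(z)}{\Psi(z)}\right)^{s-1}\ge\frac{e^{(s-1)h}-1}{(s-1)h}.$$

Taking the infimum over $z$ gives $\alpha\ge R_s(h)$. Proposition 1 now gives $\alpha_*(f)=\inf_h R_s(h)$.

Finally, put $x=(s-1)h$. The derivative of $\ln R_s$ has the sign of $x/(1-e^{-x})-s$, and $x/(1-e^{-x})$ increases from $1$ to $\infty$. So $h_s$ is the unique minimizer. At this point $e^x-1=xe^x/s$, which gives the closed form. ∎

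### 4.2 Discussion of Structural Properties

(**Numerical values**) We have $h_2\approx1.5936$ and $h_3\approx1.4107$. In general $1<h_s<s/(s-1)$, where the first inequality follows from $e^{s-1}>s$. Since $e^h/h$ increases for $h>1$,

$$\frac{e^{s-1}}{s}<\alpha_*(f)<\frac{e^s}{s}\Big(1-\frac1s\Big)^{s-1}.$$

Thus the lower bound of [7] is asymptotically exact, although it is not attained for any $s$.

(**Capacity**) Let $\bar\lambda$ be the least capacity with which the instance can be served offline, and let $\psi(\bar z)=\bar\lambda$. By Lemma 1(a), servers beyond $\bar z+1$ receive nothing. With $\Psi(z)=e^{hz}$, the online rate therefore never exceeds $\Psi(\bar z+1)=(e^h/h)\bar\lambda$.

(**One schedule for all exponents**) The choice $h=1$ does not depend on $s$. It needs capacity at most $e\bar\lambda$, matching the optimal factor of [6]. It is also $(e^{s-1}-1)/(s-1)$-competitive for all $s>1$ at once, which is about $1.72$ for $s=2$ and $3.19$ for $s=3$.

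## 5. Extensions: Valuations and Posted Prices

Suppose now that customer $n$ has a private value $v_n\ge0$ for having her whole demand served on time, and may leave without buying. Her demand and deadline are also private. The *social cost* is the supply cost plus the values of the unserved customers. It equals the total value of all customers minus the social welfare.

Let $\Psi$ satisfy $\mathsf D(\alpha)$, and let $A$ be the set of requests sold so far. The provider offers the arriving customer each possible request $j$, consisting of a demand and a deadline, at the price

$$\pi(j)=\alpha\big(C_{\mathsf{opt}}(A\cup\{j\})-C_{\mathsf{opt}}(A)\big).$$

Sold requests are served by $\mathrm{VS}_\Psi$.

**Theorem 3.** This mechanism is incentive compatible in values, demands and deadlines, and its payments always cover its supply cost. For $f(y)=ay^s$, its social cost is at most

$$\big(1+\alpha^{1/(s-1)}\big)^{s-1}$$

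times the offline minimum.

The proof is given in Appendix B. With $\alpha=\alpha_*(f)$, the ratio is below $2.55$ for $s=2$ and below $7.17$ for $s=3$, compared with $4$ and $27$ in [9]. It is at most $(1+e)^{s-1}$ in general, because $\alpha_*(f)\le R_s(1)\le e^{s-1}$.

## 6. Conclusion

We characterized the optimal competitive ratio for serving deferrable demand under convex supply costs, and computed it for online speed scaling at every exponent. The exact ratio remains open for the social cost of Section 5. It is also open when the provider knows an upper bound on the offline peak rate in advance.

## Appendix A. Proof of Theorem 1

### A.1 Mathematical Preliminaries

We use one classical fact [13]. A server of rate $\lambda$ running EDF meets all deadlines provided that, for every interval $I$, the demand with windows inside $I$ is at most $\lambda|I|$.

**Lemma 2.** For $0\le\lambda\le\mu$ and all sets $A,B$ of customers,

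$$L_\mu(A)+L_\lambda(B)\le L_\lambda(A\cup B)+L_\mu(A\cap B).$$

*Proof.* Let $S\subseteq A$ and $T\subseteq B$ attain the two maxima on the left. The length of a union is monotone and submodular, so

$$0\le\ell(S\cup T)-\ell(T)\le\ell(S)-\ell(S\cap T).$$

Hence $\lambda\ell(S\cup T)+\mu\ell(S\cap T)\le\mu\ell(S)+\lambda\ell(T)$. Also $r(S\cup T)+r(S\cap T)=r(S)+r(T)$. Now use $S\cup T$ and $S\cap T$ on the right. ∎

*Proof of Lemma 1.* (a) Continuity is clear, and $L_0(J)=r(J)$ gives $x_n(0)=0$. Monotonicity is Lemma 2 with $A=[n]$ and $B=[n-1]$. If $[n]$ can be served at rate at most $\lambda$, then $r(S)\le\lambda\ell(S)$ for all $S\subseteq[n]$. Hence $L_\lambda([n])=L_\lambda([n-1])=0$.

(b) Lemma 2 with $\mu=\lambda$ shows that $L_\lambda$ is supermodular. For any set $J$, therefore,

$$\sum_{n\in J}\big(r_n-x_n(\lambda)\big)\ge\sum_{n\in J}\big(L_\lambda(J\cap[n])-L_\lambda(J\cap[n-1])\big)=L_\lambda(J)\ge r(J)-\lambda\ell(J).$$

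So $\sum_{n\in J}x_n(\lambda)\le\lambda\ell(J)$, which implies the EDF condition.

(c) Every schedule for $J$ delivers at least $r(S)$ units in the union of the windows of any $S\subseteq J$. Hence

$$\int(y(t)-\lambda)^+\,dt\ge L_\lambda(J).\tag{3}$$

By convexity, some optimal schedule is constant between consecutive arrival times and deadlines. Fix such a schedule. Let $E=\{t:y(t)>\lambda\}$, and let $S$ be the customers served during $E$. Up to endpoints, their windows lie inside $E$, since otherwise moving a little service out of $E$ would lower the cost. Thus

$$\int(y-\lambda)^+\,dt=\int_Ey\,dt-\lambda|E|\le r(S)-\lambda\ell(S).$$

So this schedule attains equality in (3) for every $\lambda$. Since $f(y)=f'(0)y+\int_0^\infty(y-\lambda)^+\,df'(\lambda)$, we obtain

$$C_{\mathsf{opt}}(J)=f'(0)\,r(J)+\int_0^\infty L_\lambda(J)\,df'(\lambda).$$

This is supermodular in $J$. Substituting $L_\lambda(\mathcal N)=\sum_n(r_n-x_n(\lambda))$ and integrating by parts gives (1). ∎

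### A.2 Sufficiency

Let $B_t$ be the set of virtual servers that are busy at time $t$. It is measurable, because a server's backlog depends continuously on its index. Put

$$Y_t(u)=\int_{-\infty}^u\psi(z)\mathbf 1_{B_t}(z)\,dz.$$

Then $Y_t(u)\le\Psi(u)$ and $y(t)=Y_t(\infty)$. The chain rule gives

$$f(y(t))=\int_{B_t}f'(Y_t(u))\,\psi(u)\,du\le\int_{B_t}f'(\Psi(u))\,\psi(u)\,du.$$

Write $\xi_n(z)=x_n(\psi(z))$. The total busy time of server $u$, multiplied by $\psi(u)$, equals its total work $\sum_n(\xi_n(u)-\xi_n(u-1))$. Integrating over time and exchanging the order of integration, we get

$$\begin{aligned}
\int f(y(t))\,dt&\le\sum_n\int_{\mathbb R}f'(\Psi(u))\big(\xi_n(u)-\xi_n(u-1)\big)\,du\\
&=\sum_n\int_{\mathbb R}\left(\int_z^{z+1}f'(\Psi(u))\,du\right)d\xi_n(z)\\
&\le\alpha\sum_n\int_{\mathbb R}f'(\psi(z))\,d\xi_n(z).
\end{aligned}$$

By (1), the last expression equals $\alpha\,C_{\mathsf{opt}}(\mathcal N)$. ∎

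### A.3 A Family of Hard Instances

**Lemma 3.** Let $m\ge1$ and $M\ge0$ be integers, and let $0<\lambda_0<\dots<\lambda_M$. For $k\ge0$, put

$$y_k=\frac1{m+1}\sum_{j=0}^{\min\{k,M\}}\lambda_j.$$

Suppose that, for some $\beta>0$,

$$\frac1{m+1}\sum_{k=n}^{n+m-1}f'(y_k)\ge\beta f'(\lambda_n)\qquad(n=0,\dots,M).\tag{4}$$

Then no randomized online algorithm has a ratio below $\beta$, even when all deadlines equal $1$.

*Proof.* Extend the rates arbitrarily to an increasing sequence $\lambda_0<\dots<\lambda_{M+m}$, and put $P_k=f'(y_k)$. In this proof customers are numbered from $0$.

**Step 1: The reference schedule.** Take servers $0,\dots,M+m$, where server $k$ works at rate $\lambda_k$ whenever it has work. When customer $n$ arrives, each of the servers $n,\dots,n+m$ receives a full copy of her demand. Let $Q_k$ be the current backlog of server $k$. Call this server *full* at time $t$ if $Q_k=\lambda_k(1-t)$.

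Customer $0$ arrives at time $0$. If customer $n$ arrives at time $t$, her demand is

$$r_n=\lambda_n(1-t)-Q_n,$$

where $Q_n$ is measured just before the arrival. Server $n$ then becomes full. It receives no later customer, so it stays full until time $1$.

Suppose that $n$ is the latest customer. For $j\ge n$, server $j+1$ is faster than server $j$ and has received a subset of its customers, so $Q_{j+1}\le Q_j$. In particular, $Q_{n+1}\le\lambda_n(1-t)$, so the next demand is positive.

It follows that exactly the servers $0,\dots,n+m$ are busy just after customer $n$ arrives. If no one else arrives, servers $n+m,n+m-1,\dots,n+1$ empty in this order, at distinct times before $1$. The busy servers therefore always form an initial segment $0,\dots,k$. We call $(n,k)$ the *state*.

Let $y^*(t)$ be the total rate of the busy servers, divided by $m+1$. Each customer has $m+1$ copies, so $\int_0^1y^*\,dt=\sum_nr_n$.

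**Step 2: The random arrivals.** Suppose that server $k$ empties in state $(n,k)$, where $k>n$. If $n<M$, customer $n+1$ arrives at that moment with probability

$$\frac{P_k-P_{k-1}}{P_{n+1+m}-P_{k-1}},$$

where $0/0$ is read as $0$. The state then becomes $(n+1,n+1+m)$. Otherwise, and always when $n=M$, it becomes $(n,k-1)$. A state $(n,n)$ lasts until time $1$.

This defines a finitely supported distribution on instances that does not depend on the algorithm. Call $P_k$ the *price* in state $(n,k)$. The successive prices form a martingale. For $n<M$ this follows from the chosen probability, and for $n=M$ from $P_M=\dots=P_{M+m}$.

**Step 3: The offline cost.** We claim that when customer $j$ arrives, a server of rate $\lambda_{j+m}$ that had been given all earlier customers would be empty. This is trivial for $j=0$.

Suppose it holds for $j$. On receiving customer $j$, this hypothetical server has the same backlog as server $j+m$. Server $j+m$ has emptied by the time customer $j+1$ arrives. Hence the hypothetical server is empty at that time, and so is one of the larger rate $\lambda_{j+1+m}$. This proves the claim.

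For $n\ge m$, the claim shows that a server of rate $\lambda_n$ given all of the customers $0,\dots,n$ agrees with server $n$ from the arrival of customer $n-m$ onward. For $n<m$, the two agree from the start. Thus customers $0,\dots,n$ can be served at rate at most $\lambda_n$. Lemma 1(a) and (1) give

$$C_{\mathsf{opt}}\le\sum_nr_nf'(\lambda_n).\tag{5}$$

**Step 4: The reference cost.** Define $g$ by $g(0)=0$ and $g'(y)=f'(\min\{y,y_M\})$. Then $g$ is convex and $g\le f$. In state $(n,k)$ we have $g'(y^*)=P_k$, and convexity gives

$$g(y^*)\ge\frac1{m+1}\sum_{j=1}^kP_{j-1}\lambda_j.$$

The busy time of server $j$, multiplied by $\lambda_j$, is the demand it receives. Integrating, and then using (4) and (5), we obtain on every instance

$$\int_0^1g(y^*)\,dt\ge\sum_n\frac{r_n}{m+1}\sum_{j=n+1}^{n+m}P_{j-1}\ge\beta\,C_{\mathsf{opt}}.\tag{6}$$

**Step 5: The cost of any online algorithm.** Let $y$ be the rate of an online algorithm. Divide $[0,1]$ into phases of constant state. Add empty phases at the final price, so that the phases are always numbered $0,\dots,T$. Let $p_i$ be the price in phase $i$, and let $D_i$ be the integral of $y-y^*$ over that phase. Both schedules deliver the total demand, so $\sum_iD_i=0$.

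The first $i$ transitions determine both endpoints of phase $i$ and all arrivals before its end. Together with the algorithm's random bits, they therefore determine the bounded variable $D_i$. The martingale property gives $\mathbb E[p_iD_i]=\mathbb E[p_TD_i]$. Hence

$$\mathbb E\sum_ip_iD_i=\mathbb E\Big[p_T\sum_iD_i\Big]=0.$$

In phase $i$ we have $f(y)\ge g(y)\ge g(y^*)+p_i(y-y^*)$. With (6), this yields

$$\mathbb E\int_0^1f(y)\,dt\ \ge\ \mathbb E\int_0^1g(y^*)\,dt\ \ge\ \beta\,\mathbb E\,C_{\mathsf{opt}}.$$

So the algorithm has ratio at least $\beta$ on some instance in the support. ∎

### A.4 Necessity

Let $G(p)=(f')^{-1}(p)$ for $p\ge f'(0)$, and $G(p)=0$ for smaller $p$. The function $G$ is continuous, nondecreasing and unbounded, and $f'(G(p))\ge p$.

**Step 1: A discrete solution.** Fix $m\ge8$ and put $\beta=\alpha+1/m$. Set $y_k=m$ for $k\ge0$. For $n=0,-1,-2,\dots$, as long as $y_n>0$, define

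$$\lambda_n=G\left(\frac1{\beta(m+1)}\sum_{k=n}^{n+m-1}f'(y_k)\right),\qquad y_{n-1}=y_n-\frac{\lambda_n}{m+1}.\tag{7}$$

Both $y_n$ and $\lambda_n$ are nondecreasing in $n$. We claim that $y_n>0$ for all $n$.

Otherwise, $y_{q-1}\le0<y_q$ for some $q\le0$. Then $\lambda_q>0$, so $y_q<\dots<y_0$. It follows that $\lambda_q<\dots<\lambda_0$, and that

$$\beta f'(\lambda_n)=\frac1{m+1}\sum_{k=n}^{n+m-1}f'(y_k)\qquad(q\le n\le0).$$

Moreover, for $k\ge q$,

$$\frac1{m+1}\sum_{j=q}^{\min\{k,0\}}\lambda_j=y_k-y_{q-1}\ge y_k.$$

After renumbering, the rates $\lambda_q,\dots,\lambda_0$ therefore satisfy (4). Lemma 3 excludes every ratio below $\beta>\alpha$, contrary to the hypothesis. This proves the claim.

**Step 2: Normalization.** Let $\Psi_m$ be the piecewise linear function with value $y_k$ at $k/(m+1)$. It is positive and nondecreasing. To the left of its final constant part it is convex, with slopes $\lambda_n$.

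Choose $y^\circ$ with $f'(y^\circ)\ge2(\alpha+1)f'(1)$. By (7), $\lambda_n\ge1$ whenever $y_n\ge y^\circ$. For $m>y^\circ$, the function $\Psi_m$ therefore takes the value $y^\circ$. Translate it so that $\Psi_m(0)=y^\circ$.

**Step 3: Local bounds.** Suppose that $\Psi_m(z)\le B<m$. Since $\Psi_m\ge0$, some linear piece overlapping $[z-\frac14,z]$ has slope $\lambda_n\le4B$. In the corresponding sum in (7), at least $(m+1)/3$ terms come from grid points at or beyond $z+\frac14$. Hence

$$\tfrac13f'\big(\Psi_m(z+\tfrac14)\big)\le\beta f'(\lambda_n)\le(\alpha+1)f'(4B).$$

Since $f'$ is unbounded, this bounds $\Psi_m(z+\frac14)$ in terms of $B$ alone. Starting from $z=0$ and repeating, we see that the functions $\Psi_m$ are uniformly bounded on every compact interval. In particular, their constant parts move off to $+\infty$.

**Step 4: The limit.** By convexity and Step 3, a subsequence of the $\Psi_m$ converges locally uniformly to a convex, nondecreasing function $\Psi\ge0$. The Riemann sums in (7), and hence the slopes, also converge locally uniformly. Therefore $\Psi$ is continuously differentiable, and

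$$\Psi'(z)=G\left(\frac1\alpha\int_z^{z+1}f'(\Psi(u))\,du\right).\tag{8}$$

Since $f'(G(p))\ge p$, it satisfies $\mathsf D(\alpha)$. Finally, $\Psi'\ge1$ on $[0,\infty)$, so $\Psi$ is unbounded. By (8), $\Psi'$ is unbounded as well. Thus $\Psi$ is a design function. ∎

## Appendix B. Proof of Theorem 3

Write $C=C_{\mathsf{opt}}$. The prices offered to a customer depend only on earlier sales. They are nondecreasing in the demand and nonincreasing in the deadline. Her true request is therefore a cheapest request that meets her need, and she buys it if her value exceeds its price.

Let $A$ be the final set of buyers. Their payments telescope to $\alpha C(A)$, which is at least the supply cost by Theorem 1.

Let $A^*$ be the set served by an offline solution of minimum social cost, and write $v(J)=\sum_{n\in J}v_n$. A customer in $A^*\setminus A$ has value at most her price. A customer in $A\setminus A^*$ has value at least her price. By the supermodularity of $C$, summing these inequalities in arrival order gives

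$$v(A^*\setminus A)\le\alpha\big(C(A\cup A^*)-C(A)\big),\qquad \alpha C(A\setminus A^*)\le v(A\setminus A^*).$$

By the first inequality, the online social cost is at most

$$\alpha C(A\cup A^*)+v\big(\mathcal N\setminus(A\cup A^*)\big).$$

Now let $f(y)=ay^s$, and put $\kappa=(1+\alpha^{1/(s-1)})^{s-1}$. Add the optimal schedules for $A^*$ and $A\setminus A^*$. The inequalities of Minkowski and Hölder give

$$\alpha C(A\cup A^*)\le\Big(\alpha^{1/s}C(A^*)^{1/s}+\big(\alpha C(A\setminus A^*)\big)^{1/s}\Big)^s\le\kappa\big(C(A^*)+v(A\setminus A^*)\big).$$

Since $\kappa\ge1$, the online social cost is at most $\kappa\big(C(A^*)+v(\mathcal N\setminus A^*)\big)$, which is $\kappa$ times the offline minimum. ∎
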